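# Manin's conjecture over 𝔽_q(t) for general Fano hypersurfaces of index at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and $n\ge d+2$. We prove Manin's conjecture over $\mathbb F_q(t)$, with Peyre's constant and a power saving, for a general hypersurface of degree $d$ in $\mathbb P^n_{\mathbb F_q}$. The characteristic is arbitrary and $q$ is large in terms of $n$. This needs $d+3$ variables, where the best previous result for general $d$ needs more than $2d(d-1)$. The proof applies Banerjee's sign-twisted resolution along base points to the singular space of polynomial solutions of the equation.

## 1. Introduction

Let $X=\{F=0\}\subset\mathbb P^n$ be a smooth hypersurface of degree $d\ge3$ over $\mathbb F_q$, of index $\iota=n+1-d$. The points of $X(\mathbb F_q(t))$ of height $q^e$ are the morphisms $\mathbb P^1\to X$ of degree $e$. In the absence of accumulating subsets, the conjecture of Manin and Peyre [Pe] predicts
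$$\#\mathrm{Mor}_e(\mathbb P^1,X)(\mathbb F_q)\sim\tau(X)\frac{q^{\iota e+n}}{q-1},\qquad \tau(X)=\prod_{v}\sigma_v,\qquad \sigma_v=\Big(1-\frac1{q_v}\Big)\frac{\#X(\mathbb F_{q_v})}{q_v^{\,n-1}}.$$
Here $v$ runs over the closed points of $\mathbb P^1$ and $q_v=q^{\deg v}$.

**Previous results.** The known asymptotic formulas come from the circle method.

- Lee [Le] treats all smooth hypersurfaces with $n+1>2^d(d-1)$, in characteristic greater than $d$. See also [BS2].
- Hase-Liu [HL] improves this to $n+1>2d(d-1)$ for large $q$.
- Browning and Vishe [BV] obtain a weighted asymptotic for smooth cubics in at least 8 variables.
- Sawin [Sa] treats the Fermat hypersurface in large characteristic, with $n+1\ge4d-5$ for $d\ge5$, and with 8 and 12 variables for $d=3,4$.

All of these stay above the square-root barrier $n+1=2d$.

**The new result.** Definition 2.2 gives a geometric condition on $X$, called *admissibility*. It involves only rational curves of degree at most $n/\iota$.

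**Theorem 1.** *Let $d\ge3$ and $n\ge d+2$. There is $q_0(n)$ such that the following hold for every prime power $q\ge q_0(n)$.*

*(a) The admissible hypersurfaces contain a dense Zariski open set. They make up a proportion $1-O_n(1/q)$ of the degree $d$ hypersurfaces in $\mathbb P^n_{\mathbb F_q}$.*

*(b) If $X$ is admissible, then $\tau(X)>0$, and for all $e\ge24n^5$,*
$$\left|\frac{q-1}{q^{\iota e+n}}\,\#\mathrm{Mor}_e(\mathbb P^1,X)(\mathbb F_q)-\tau(X)\right|\le q^{-e/(100n^5)}.$$

Here $X$ and $q$ stay fixed as $e\to\infty$. The first case is the general cubic form in six variables. The range $n\ge d+2$ is the natural one: for $n\le d+1$, a single $\mathbb F_q$-line carries $\gg q^{2e}$ points, at least the order of magnitude predicted for all of $X$. Unlike [HL], we do not treat every smooth hypersurface, nor equations whose coefficients depend on $t$.

**Method.** Banerjee [Ba] computes the cohomology of spaces of maps from a curve to $\mathbb P^n$ by allowing base points and then removing them with a sign-twisted hypercover. We apply this to
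$$Q_e=\{x\in H^0(\mathbb P^1,\mathcal O(e))^{n+1}:F(x)=0\}.$$
The terms of the hypercover are now built from smaller $Q_{e'}$, whose points are no easier to count. But the dual resolution involves only *local* cohomology of $Q_e$. We can compute this in a linear range of degrees, because $Q_e$ is a cone and a complete intersection, and its singularities are mostly determined by jets at the base points.

Sections 2 and 3 bound the locus where this last statement fails. Sections 4 and 5 compute the local cohomology. Sections 6 and 7 run the resolution and count points.

The passage from stable cohomology to point counts follows [EVW]. A different homological sieve is used for del Pezzo surfaces in [DLTT]. Other borrowed ideas are credited where they occur.

Throughout, $d\ge 3$ and $n\ge d+2$, so $\iota\ge3$ and $n\ge5$. We put
$$a_e=\iota e-2,\qquad N_e=\iota e+n,\qquad e_0=\lfloor n/\iota\rfloor .$$

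## 2. Admissible hypersurfaces

Let $X$ be a hypersurface over an algebraically closed field. Let $\overline M_p(e)$ be the fibre over $p\in X$ of the evaluation map from the coarse Kontsevich space $\overline M_{0,1}(X,e)$. It is projective in every characteristic [AO].

Call a stable map *reducible* if its domain is. Call an irreducible closed family *unbreakable* if it has no reducible member. We use two standard facts.

**(S1)** Reducible maps are locally cut out by one equation on the moduli stack. So in an irreducible closed family with irreducible general member, they form a set that is empty or of pure codimension one.

**(S2)** (Bend and break, [Ko, II.5].) The curves of an unbreakable family $B$ through a fixed point sweep out a variety of dimension $\dim B+1$. Thus $\dim B\le n-2$ in $X$, and $\dim B\le n-1$ in $\mathbb P^n$.

Suppose $X$ and $p$ are defined over an algebraically closed field $k$, and $f$ is a point of $\overline M_p(e)$ over an extension of $k$. Write $\dim_k f$ for the dimension of its closure over $k$, and put $c(f/k)=a_e-\dim_kf$.

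Let $g$ be such a stable map, with $\nu$ nodes. Root its dual tree at the marked point and order the components $C_w$ with parents before children. The restriction $g_w$ to $C_w$ is pointed by the special point nearest the root, with image $p_w$.

Build a tower of algebraically closed fields, one component at a time. On a non-contracted component, first adjoin the moduli of $g_w$, and then, one by one, the positions of the nodes leading to its children. On a contracted component, adjoin the moduli of its special points. Let $k_w$ be the field reached just before $C_w$, so that $p_w\in X(k_w)$. Let $u$ be the number of node positions on non-contracted parents that are algebraic when adjoined.

**Lemma 2.1.** *With the sum over non-contracted components,*
$$\dim_kg\le a_e-\nu-u-\sum_w c(g_w/k_w).$$

*Proof.* Let $C_w$ have degree $e_w$ and $n_w$ children. A contracted component adds at most $n_w-2$ to the transcendence degree. A non-contracted one adds $\iota e_w-2-c(g_w/k_w)+n_w$, less its share of $u$. There are $\nu+1$ components, and $\sum n_w=\nu$. ∎

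If $\nu\ge1$, stability forces every $e_w<e$.

For smooth $X$ put
$$\mathcal T=\ker\big(\nabla F:\mathcal O_X(1)^{n+1}\to\mathcal O_X(d)\big).$$
This rank $n$ bundle is an extension of $T_X$ by $\mathcal O_X$. For $f:\mathbb P^1\to X$ of degree $e$, let $\mu(f)$ be the least degree of a summand of $f^*\mathcal T$. The summands have degree at most $e$ and total degree $\iota e$, so
$$-(d-2)e\le\mu(f)\le e.\tag{2.1}$$

A *trap of degree $e$* is an irreducible closed $X'\subseteq X$ with the following property. For the geometric generic point $p$ of $X'$, the space $\overline M_p(e)$ has an unbreakable component of dimension $a_e$ whose curves all lie in $X'$.

**Definition 2.2.** A smooth $X$ is *admissible* if the following hold over the algebraic closure.

- **(A1)** $\dim\overline M_p(e)\le a_e$ for all $p\in X$ and $1\le e\le e_0$.
- **(A2)** There is no trap of degree $e$ with $2\le e\le e_0$.
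- **(A3)** The pointed lines with $\mu<0$ form a family of dimension less than $n-1+a_1$.
- **(A4)** For $p$ outside a closed set of dimension at most 1, no hyperplane of the embedded tangent space at $p$ contains an $a_1$-dimensional family of lines of $X$ through $p$.

Let $\mathbf P$ be the projective space of degree $d$ hypersurfaces, and let $\mathcal X\to\mathbf P$ be the universal hypersurface.

**Proposition 2.3.** *The admissible hypersurfaces contain a constructible subset of $\mathbf P_{\mathbb Z}$ that is dense in every fibre over $\operatorname{Spec}\mathbb Z$.*

This gives Theorem 1(a), since in each fibre the complement lies in a hypersurface of bounded degree. In characteristic zero, (A1) is a theorem of Riedl and Yang [RY]. We follow their method of borrowing curves from nearby hypersurfaces, as presented by Tseng [Ts], and extend it to traps.

*Proof.* Smoothness, (A1), (A3) and (A4) are constructible conditions. So for these it suffices to treat a general $X$ over an algebraically closed field.

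A variety of dimension $r$ imposes at least $\binom{r+j}{j}$ conditions on forms of degree $j$, by finite projection to $\mathbb P^r$. An integral curve other than a line imposes at least $2j+1$, because $\dim UV\ge\dim U+\dim V-1$ for nonzero subspaces of a domain.

*Step 1: lines.* The triples $p\in\ell\subset X$ form an irreducible variety of dimension $\dim\mathbf P+n-1+a_1$. The condition $\mu(\ell)\ge0$ says that the partial derivatives of $F$ span $H^0(\ell,\mathcal O(d-1))$. It is open, and nonempty since $n-1\ge d$. This gives (A3).

At $p=(1:0:\dots:0)$ write $F=\sum_{j\ge1} x_0^{d-j}f_j$. The lines through $p$ are given by $f_1=\dots=f_d=0$ in $\mathbb P^{n-1}$.

If (A4) fails at $p$, then $f_2,\dots,f_d$ is not a regular sequence on some $\mathbb P^{n-3}\subset\{f_1=0\}$. At the first failure, $f_j$ vanishes on a component of dimension $n-1-j$ of the preceding intersection.

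- For $j\le n-3$, this has codimension at least $\binom{n-1}{j}\ge2n-4$.
- For $j=d=n-2$, the component is a curve. If it is not a line, the codimension is at least $2n-3$. If it is a line, then $X$ contains a plane. A general $X$ does not, since $\binom{d+2}2>3(n-2)$.

The point $p$ and the hyperplane depend on $2n-3$ parameters. This gives (A4).

*Step 2: level hypersurfaces.* Allow $X$ to be singular. Put $\delta(p)=1$ at singular points and $\delta(p)=0$ elsewhere. Call $X$ *$e$-level* if

(i) $\operatorname{Sing}X$ contains no rational curve of degree at most $e$, and

(ii) $\dim\overline M_p(e')\le a_{e'}+\delta(p)$ for all $p$ and all $e'\le e$.

Let $e\ge 2$ and let $X$ be $(e-1)$-level. Then
$$\text{the reducible maps in }\overline M_p(e)\text{ have dimension}\le a_e-1+\delta(p).\tag{2.2}$$
To see this, apply Lemma 2.1 with $c(g_w/k_w)\ge-\delta(p_w)$. Charge the term of each non-root component to the node joining it to its parent. A node then lowers the bound by at least $1-\delta(p_w)\ge0$. A node on a non-contracted parent lowers it by at least 1, since by (i) it counts towards $u$ if its image is singular. A non-contracted root raises the bound by at most $\delta(p)$ and carries such a node. A contracted root carries a node mapping to $p$. Both cases give (2.2).

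Also, the degree $e$ covers of lines through $p$ have dimension at most
$$a_1+\delta(p)+2e-2<a_e+\delta(p).\tag{2.3}$$

Let $Z_e\subset\mathbf P$ be the closure of the set of hypersurfaces that are not $e$-level. We prove by induction that
$$\operatorname{codim}Z_e>\gamma_e:=\sum_{e<e'\le e_0}(2n+1-\iota e')\qquad(1\le e\le e_0).\tag{2.4}$$
The case $e=e_0$ gives (A1).

First consider (i). Being singular along a given line imposes $nd+1$ conditions. Any curve degenerates to a line under a one-parameter group, so it imposes at least as many. Rational curves of degree at most $e$ have at most $(n+1)(e+1)-4$ parameters. So (i) fails in codimension at least $n(d-e-1)-e+4$.

For $e<e_0$ we have $d\ge3e_0-2$, hence $d-e-1\ge2(e_0-e)$. Also $\gamma_e\le2n(e_0-e)-3e-2$. So this codimension exceeds $\gamma_e$. For $e=e_0$ it suffices that a general $X$ is smooth.

Next consider (ii) for $e=1$. The count of Step 1, done in $\mathbb P^{n-1}$, shows that it fails in codimension at least $\binom n2$ in $\mathcal X$. So it fails in codimension at least $\binom{n-1}2$ in $\mathbf P$. Since $\iota\ge3$ and $e_0\le n/3$,
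$$\gamma_1\le \tfrac12n^2-\tfrac{13}6n+2<\tbinom{n-1}2 .$$

*Step 3: borrowing curves.* Let $2\le e\le e_0$ and assume (2.4) for $e-1$. Let $\mathcal M\subset\mathbf P\times\overline M_{0,1}(\mathbb P^n,e)$ be the space of maps into the fibres of $\mathcal X$.

**Claim.** Let $\mathcal A\subset\mathcal M$ be irreducible, closed and $\mathrm{PGL}_{n+1}$-invariant, with image $\mathcal Z\subset\mathbf P$. Suppose that the fibres of $\mathcal A\to\mathcal Z$ have dimension at least $a_e+1$, that some member of $\mathcal A$ is not a cover of a line, and that $\mathcal A$ has no reducible member over $\mathbf P\setminus Z_{e-1}$. Then $\operatorname{codim}\mathcal Z>\gamma_e$.

Suppose not. A general linear space $L\subset \mathbf P$ of dimension $\gamma_{e-1}$ misses $Z_{e-1}$, and
$$\dim\mathcal A_L\ge\gamma_{e-1}-\gamma_e+a_e+1=2n.$$
The image $I$ of $\mathcal A$ in $\overline M_{0,1}(\mathbb P^n,e)$ has dimension at least $3n-2$, because by invariance its curves pass through three general points.

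If the general fibre of $\mathcal A\to I$ has dimension at least $\operatorname{codim}L$, then $\mathcal A_L$ surjects onto $I$. Otherwise $\mathcal A_L$ is generically finite over its image. Either way its image is a complete family of irreducible pointed curves of dimension at least $2n$. This contradicts (S2), and the Claim follows.

*Step 4: the inductive step for (2.4).* Consider the set where the local fibre dimension of $\mathcal M\to\mathcal X$ exceeds $a_e+\delta(p)$. Let $\mathcal A$ be a component of its closure that does not lie over $Z_{e-1}$. Let $\mathcal B\subset\mathcal X$ be its image, and let $\delta$ be the generic value of $\delta(p)$ on $\mathcal B$.

Then $\dim\mathcal A\ge\dim\mathcal B+a_e+\delta+1$. By (2.2), the reducible members over $\mathbf P\setminus Z_{e-1}$ have dimension at most $\dim\mathcal B+a_e+\delta-1$. By (S1) there are none. By (2.3) the Claim applies, and (2.4) follows.

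*Step 5: traps.* Fix $2\le e\le e_0$ and put $\mathcal Y_0=\mathcal X_{\mathbb Z}$. Consider the constructible set of $(X,p)$ such that $\overline M_p(e)$ has an unbreakable component of dimension $a_e$ whose curves lie in $\mathcal Y_j$. Let $\mathcal Y_{j+1}$ be its closure. This decreasing chain stabilises at an invariant closed set $\mathcal Y_\infty$, which contains every trap of degree $e$. It suffices to show that the image of $\mathcal Y_\infty$ contains no fibre of $\mathbf P_{\mathbb Z}$.

Otherwise some component of $\mathcal Y_\infty$ maps onto $\mathbf P_{\mathbb Z}$ or onto a fibre. Over an algebraically closed field of the corresponding characteristic, we get an invariant irreducible component $\mathcal Y$ that dominates $\mathbf P$ and whose geometric generic point carries such a family $B$. The curves of $B$ lie in $\mathcal Y$, since they are irreducible and pass through a point on no other component.

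Let $\mathcal A$ be a component containing $B$ of the space of maps in $\mathcal M$ with image in $\mathcal Y$. The components of the geometric generic fibre of $\mathcal A\to\mathcal Y$ are the conjugates of $B$. So this fibre has dimension $a_e$ and no reducible member. Being a component, $\mathcal A$ is the full preimage of its image $\mathcal A_0$ under forgetting the marked point.

Suppose $\mathcal A$ has a reducible member over $\mathbf P\setminus Z_{e-1}$. By (S1), $\mathcal A_0$ has a divisor of such maps. Mark a general point of a non-contracted component. This gives a divisor of reducible maps in $\mathcal A$, and by (i) its general marked point maps to a smooth point. By (2.2) this divisor dominates $\mathcal Y$, a contradiction.

The fibres of $\mathcal Y\to\mathbf P$ contain curves, so by (2.3) the Claim applies with $\mathcal Z=\mathbf P$. It gives $0>\gamma_e$, which is absurd. ∎

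## 3. Curves with small μ are rare

From now on $X$ is admissible. In this section it is defined over an algebraically closed field $k_0$. Put $\varepsilon=1/(3n^4)$.

**Proposition 3.1.** *For all $e\ge1$, $p\in X$ and $r\ge 0$, the irreducible maps in $\overline M_p(e)$ with $\mu\le r$ have dimension at most*
$$a_e-\max\{0,\ \varepsilon(e-2nr-n^4)\}.$$

Linear bounds of this kind were known with exponentially many variables [BS2], and in characteristic zero away from accumulating maps [LRT].

*Proof.* Let $k\supset k_0$ be algebraically closed and $p\in X(k)$. Let $f$ be an irreducible map in $\overline M_p(e)$ over an extension of $k$, with closure $B$ over $k$. Write $c=c(f/k)$. We define three further invariants.

- $W(f)\subset\mathcal T_p^\vee$ is the space of values at the marked point of sections of $f^*\mathcal T^\vee(\mu(f))$. It is nonzero. These sections are determined by their value at any one point.
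- $\theta(f/k)$ is the largest $j$ such that $\dim(U\cap W(f))\le\max(0,\dim U-j)$ for all subspaces $U\subset\mathcal T_p^\vee$ defined over $k$.
- $h(f)=\dim X_f-\dim X_p$, where $X_f\supset X_p$ are the closures over $k_0$ of the image of $f$ and of $p$.

Both $\theta$ and $h$ lie in $[0,n-1]$. Put $\Psi=2n\mu+\theta+n^3h$, so that $0\le\Psi-2n\mu\le n^4$. It suffices to prove, by induction on $e$ and for all $k$, $p$ and $f$, that
$$c\ge0\qquad\text{and}\qquad c\ge\varepsilon(e-\Psi).\tag{3.1}$$

*Case 1: $B$ is unbreakable.* By (S2), $c\ge\iota e-n$. With (A1) this gives $c\ge0$. By (2.1), $e-2n\mu\le2n^2e$. If $c\ge1$, then $c\ge e/n$, and (3.1) follows.

Suppose $c=0$, so $e\le e_0\le n/3$. If $h\ge1$, then $\Psi\ge e$ and we are done. If $h=0$, then $X_p$ is a trap, so $e=1$ by (A2).

The lines of $B$ then lie in $X_p$, so $\dim X_p\ge2$. Hence $p$ is outside the exceptional set of (A4). These lines lie in the embedded tangent space of $X_p$ at its smooth point $p$, so (A4) forces $X_p=X$. Now (A3) gives $\mu\ge0$, and so $\mu=0$ because $\iota<n$.

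Every element of $W(f)$ kills the subbundle $\mathcal O(1)^2\subset f^*\mathcal T$ given by the line. By (A4), $W(f)$ therefore contains no nonzero vector defined over $k$. Thus $\theta\ge1$ and $\Psi\ge e$.

*Case 2: $B$ has a reducible member.* By (S1), $f$ specialises over $k$ to a reducible $g$ with $\dim_kg=\dim B-1$. Write $c_w,\mu_w,\theta_w,\Psi_w$ for the invariants of $g_w/k_w$. Lemma 2.1 gives
$$c\ge\sum c_w+\nu-1+u.\tag{3.2}$$
In particular $c\ge0$.

Realise the specialisation over a complete discrete valuation ring with algebraically closed residue field. Using sections through smooth points, choose a line bundle $\mathcal L$ on the total curve with degree $\mu_w$ on each $C_w$ (and degree 0 on contracted components). A section of $g^*\mathcal T^\vee\otimes\mathcal L$ that vanishes at the marked point vanishes on each component in turn. Semicontinuity gives
$$\mu\ge\sum\mu_w.$$

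If $(\nu,u)\ne(1,0)$, then $\nu-1+u\ge(\nu+1)/3$, while $\Psi\ge\sum\Psi_w-(\nu+1)n^4$. So (3.1) follows from (3.2) and induction.

If $(\nu,u)=(1,0)$, there are two components $g_1,g_2$, neither contracted, and $p_2$ is a generic point of the image of $g_1$. Hence $X_{p_2}=X_{g_1}$ and $X_{g_2}\subset X_f$, so $h(f)\ge h(g_1)+h(g_2)$. It remains to show $\Psi\ge\Psi_1+\Psi_2$. If $\mu>\mu_1+\mu_2$, this holds because $\theta_1+\theta_2<2n$.

Suppose $\mu=\mu_1+\mu_2$, and let $U$ be defined over $k$. Evaluating sections at the node carries $U\cap W(g_1)$ isomorphically to a subspace $U'\subset\mathcal T_{p_2}^\vee$ defined over $k_2$. Apply semicontinuity to the sheaf of sections whose marked value lies in $U$. We get
$$\dim(U\cap W(f))\le\dim(U'\cap W(g_2))\le\max(0,\dim U-\theta_1-\theta_2).$$
So $\theta\ge\theta_1+\theta_2$, as required. ∎

Let $M_e\subset Q_e$ be the open set of tuples without base points. It is a $\mathbb G_m$-torsor over $\mathrm{Mor}_e(\mathbb P^1,X)$. A nonzero $x\in Q_e$ is the product of a binary form of some degree $b$ and an element of $M_{e-b}$. The latter defines a map $f_x:\mathbb P^1\to X$.

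For $K\ge1$, let $\mathrm{Bad}_{e,K}\subset Q_e$ be the closure of the set consisting of $0$ and all $x$ with
$$\mu(f_x)<K+2db.$$

**Corollary 3.2.** *We have $\dim Q_e\le N_e$. If $K,R\ge1$ and $e\ge2n^4(K+2dR)$, then $\dim\mathrm{Bad}_{e,K}\le N_e-R-2$.*

*Proof.* Passing from $\overline M_p(e)$ to $M_e$ adds $n+2$ parameters, and $\dim M_0=n$. So the stratum with given $b$ has dimension at most $b+N_{e-b}=N_e-(\iota-1)b$. By Proposition 3.1, its bad part has dimension at most
$$N_e-2b-\varepsilon\big(e-b-2n(K+2db)-n^4\big)\le N_e-\varepsilon(e-2nK-n^4)\le N_e-R-2.\qquad∎$$

## 4. The singularities of Q_e depend on jets

We work over an algebraically closed field $k$, with constructible complexes over $\Lambda=\overline{\mathbb Q}_\ell$, where $\ell$ is invertible in $k$. Write $D^{\ge w}$ for the ordinary t-structure and ${}^pD^{\ge w}$ for the perverse one. We use the following facts from [BBD, §§2.2, 4.1].

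**(P1)** If $\dim Y\le r$, then ${}^pD^{\ge w}(Y)\subset D^{\ge w-r}(Y)$. For quasi-finite $f$, the functors $Rf_*$ and $f^!$ preserve ${}^pD^{\ge w}$.

**(P2)** If $Y'\subset Y\times\mathbb A^r$ is defined by $c$ equations, then pullback sends ${}^pD^{\ge w}(Y)$ to ${}^pD^{\ge w+r-c}(Y')$. In particular $\Lambda\in{}^pD^{\ge N_e}(Q_e)$.

Call a morphism $Y\to\mathcal N$ *locally split* at a point if, on an étale neighbourhood, it is a smooth map to some product $\mathcal N\times\mathcal N'$ followed by the projection. Smooth base change and the Künneth formula [De1] give:

**(P3)** Near a point where a morphism is locally split, pullback along it commutes with $Rj_*$ and $j^!$ for all locally closed immersions $j$.

We also need Springer's contraction lemma.

**Lemma 4.1.** *Let $a:\mathbb A^1\times Y\to Y$ be an action of the multiplicative monoid, and put $Y_0=a(0,Y)$. If $a^*\mathcal F\cong\mathrm{pr}^*\mathcal F$ on $\mathbb G_m\times Y$, then $R\Gamma(Y,\mathcal F)\to R\Gamma(Y_0,\mathcal F)$ is an isomorphism.*

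*Proof.* We may assume $\mathcal F|_{Y_0}=0$. Then $a^*\mathcal F\cong j_!\Lambda\boxtimes\mathcal F$, where $j:\mathbb G_m\hookrightarrow\mathbb A^1$. This has no cohomology, and the identity of $R\Gamma(Y,\mathcal F)$ factors through its cohomology. ∎

Let $\hat X$ be the affine cone over $X$ and put $X^\circ=\hat X\setminus0$. Partition $X^\circ$ into the sets $X_j^\circ$ on which $\partial_jF$ is the first nonzero partial derivative. View elements of $Q_e$ as tuples of polynomials in $t$ of degree at most $e$. For finite $T\subset\mathbb P^1$, let $Q_e^T\subset Q_e$ be the open set of $x$ with no base point in $T$.

Let $S$ be a point or $\mathbb A^1$, and let $P\in\mathcal O(S)[t]$ be monic of degree $K$, with $1\le K\le e$. Put
$$J_P=\{(s,\xi):\xi\in(k[t]/P_s)^{n+1},\ F(\xi)=0\},$$
and let $\mathrm{ev}:S\times Q_e\to J_P$ be reduction modulo $P$. Write $x=\xi+Px'$. Then $S\times Q_e$ is given over $J_P$ by $(n+1)(e+1-K)$ variables and $de+1-K$ equations. By (P2),
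$$\mathrm{ev}^*\big({}^pD^{\ge nK}\big)\subset{}^pD^{\ge N_e}.\tag{4.1}$$
The same holds over any locally closed subset of $J_P$.

Fix $s\in S(k)$ and let $T$ be the set of roots of $P_s$. Given $m:T\to\mathbb Z_{\ge0}$ with $|m|=\sum m_v\le e$, and $i:T\to\{0,\dots,n\}$, put
$$E=\prod_{v\in T}(t-v)^{m_v},\qquad P'=P_sE^{2d-3},$$
$$Z_{m,i}=\{(s,Ey):y\in Q_{e-|m|},\ y(v)\in X^\circ_{i_v}\text{ for }v\in T\},$$
$$Y_{m,i}=\{\eta\in J_{P'}:\eta(v)\in X_{i_v}^\circ\text{ for }v\in T\}.$$
The $Z_{m,i}$ stratify $\{s\}\times(Q_e\setminus0)$. Let $\mathrm{ev}':Z_{m,i}\to Y_{m,i}$ be reduction of $y$ modulo $P'$.

**Lemma 4.2.**

*(a) The map $\mathrm{ev}$ is locally split at $(s,x)$ for every $x\in Q_e^T\setminus\mathrm{Bad}_{e,K}$.*

*(b) Let $\mathcal G\in{}^pD^{\ge nK}(J_P)$. There is $G'\in{}^pD^{\ge n\deg P'+\iota|m|}(Y_{m,i})$ such that the $!$-restriction of $\mathrm{ev}^*\mathcal G$ to $Z_{m,i}$ is isomorphic to $\mathrm{ev}'^*G'$ outside $\mathrm{Bad}_{e,K}$.*

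*Proof.* We adapt Drinfeld's finite-dimensional model for arc spaces [Dr].

*The model.* Put
$$A_j^0=\prod_{i_v=j}(t-v)^{(d-1)m_v},\qquad\alpha=\sum_j\deg A_j^0=(d-1)|m|.$$
For monic polynomials $A_j$ with $\deg A_j=\deg A_j^0$, write $A=\prod A_j$ and $P_j=PA^2/A_j$. Taylor's formula gives the following over any ring.

(∗) If $x_j\equiv x_j'\bmod P_j$ and $A_j\mid\partial_jF(x)$ for all $j$, then $A_j\mid\partial_jF(x')$ for all $j$, and $F(x)\equiv F(x')\bmod PA^2$.

Let $\mathcal N$ be the $S$-scheme of tuples $(A_j,\xi_j)_{0\le j\le n}$ with
$$\deg\xi_j<\deg P_j,\qquad A_j\mid\partial_jF(\xi),\qquad PA^2\mid F(\xi).$$
Reduction modulo $P$ defines $\psi:\mathcal N\to J_P$. Over $J_P$, the scheme $\mathcal N$ has $2(n+1)\alpha$ variables and $3\alpha$ equations. So by (P2), $\psi^*\mathcal G$ lies in perverse degrees at least
$$nK+(2n-1)\alpha=n\deg P'+\iota|m|.\tag{4.2}$$

Let $\tilde Q\to S\times Q_e$ parametrise the choices of $(A_j)$ such that each $A_j$ divides $\partial_jF(x)$ and is coprime to the quotient. This map is étale, because coprime factorisations lift uniquely. By (∗), reducing each $x_j$ modulo $P_j$ defines $\rho:\tilde Q\to\mathcal N$, and $\psi\rho$ is induced by $\mathrm{ev}$.

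Let $\mathcal N_0\subset\mathcal N$ be the locus over $s$ where $A_j=A_j^0$ and $\xi=E\eta$ with $\eta(v)\in X^\circ_{i_v}$ for $v\in T$. Then $\rho^{-1}(\mathcal N_0)$ maps isomorphically to $Z_{m,i}$, with reduced structures.

Locally at $v$, a point of $\mathcal N_0$ specifies $\eta_{i_v}$ modulo $P_sE^{d-2}$ and the other $\eta_j$ modulo $P'$. The only equation is $F(\eta)\equiv0\bmod P_sE^{d-2}$. Since $\partial_{i_v}F(\eta(v))\ne0$, Hensel's lemma identifies $\mathcal N_0$ with $Y_{m,i}$, and $\rho|_{Z_{m,i}}$ with $\mathrm{ev}'$.

Let $G'$ be the $!$-restriction of $\psi^*\mathcal G$ to $\mathcal N_0$. By (4.2) and (P3), part (b) follows once $\rho$ is locally split at each $x\in Z_{m,i}\setminus\mathrm{Bad}_{e,K}$. For $m=0$ we have $\rho=\mathrm{ev}$, so this also gives (a).

*Splitting.* The point $x$ may have base points outside $T$. Choose a coordinate on $\mathbb P^1$ in which they are all finite, and repeat the construction for them with $P=1$. This gives polynomials $A_j'$ with product $A'$, a $k$-scheme $\mathcal N'$, and a map to $\mathcal N\times\mathcal N'$ from an étale neighbourhood of $x$ in $\tilde Q$. We show that this map is smooth at $x$.

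Let $D$ be the sum of the zero divisors of $PA^2$ and $A'^2$. Let $D_j$ be $D$ minus the zero divisors of $A_j$ and $A_j'$. If $b$ is the degree of the base divisor of $x$, then
$$\deg D=K+2(d-1)b\le\mu(f_x)\le e.$$
Consider, at $x$, the map of sheaves
$$\nabla F(x):\bigoplus_j\mathcal O(e)(-D_j)\to\mathcal O(de)(-D).\tag{4.3}$$
It is surjective away from the base points, because $X$ is smooth. It is surjective at a base point, because the chosen partial $\partial_jF(x)$ vanishes there exactly to the order of $D-D_j$.

Its kernel contains $f_x^*\mathcal T(b)(-D)$ with torsion quotient, and this bundle has no $H^1$. So (4.3) is surjective on global sections.

Now let $\mathfrak o'\to\mathfrak o$ be a small extension of local Artin $k$-algebras with kernel $I$. Take an $\mathfrak o$-point over $x$ and a lift to $\mathfrak o'$ of its image in $\mathcal N\times\mathcal N'$. This prescribes each $x_j$ on a flat lift of $D_j$. As $\deg D_j\le e$, we can lift $x_j$ to a section $x_j'$ of $\mathcal O(e)$ with that restriction.

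By (∗), $F(x')$ vanishes on the lift of $D$. It also vanishes modulo $I$, so it lies in $I\otimes H^0(\mathcal O(de)(-D))$. By (4.3) we can correct $x'$ so that $F(x')=0$, without changing the prescribed restrictions. This proves smoothness. ∎

## 5. Values at distinct points are independent

Let $\mathrm{lc}:Q_e\to\hat X$ be the coefficient of $t^e$, that is, the value at $\infty$. For locally closed $Y\subset S\times Q_e$, the open set $Y^\infty=\{\mathrm{lc}\ne0\}$ embeds in $X^\circ\times Y$ as the closed graph of $\mathrm{lc}$.

For a complex $\mathcal F$ on $Y$, let $\Delta(Y,\mathcal F)$ be the cohomology of $X^\circ\times Y$ relative to this graph, with coefficients in $\mathrm{pr}^*\mathcal F$. This is a triangulated functor, and there is a distinguished triangle
$$\Delta(Y,\mathcal F)\to R\Gamma(X^\circ)\otimes R\Gamma(Y,\mathcal F)\to R\Gamma(Y^\infty,\mathcal F).$$
It has the following properties.

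**(Δ1)** For an immersion $j:Y'\to Y$, the triangle shows that $\Delta(Y,Rj_*\mathcal F)=\Delta(Y',\mathcal F)$. So for a stratification of $Y$, the complex $\Delta(Y,\mathcal F)$ is an iterated extension of the $\Delta$ of the $!$-restrictions to the strata.

**(Δ2)** If $\mathcal F\in{}^pD^{\ge N_e}$ and $\dim Y\le N_e-r$, then $\Delta(Y,\mathcal F)\in D^{\ge r}$. This follows from (P1).

**(Δ3)** Suppose $\mathcal F_1,\mathcal F_2\in{}^pD^{\ge N_e}(Y)$ are isomorphic outside a closed set of dimension at most $N_e-r-1$. If $\Delta(Y,\mathcal F_1)\in D^{\ge r}$, then $\Delta(Y,\mathcal F_2)\in D^{\ge r}$. This follows from (Δ1) and (Δ2).

**Proposition 5.1.** *Let $P\in k[t]$ be monic of degree $K\ge1$, with set of roots $T$. Let $Y\subset J_P$ be a locally closed set of jets that are nonzero at every point of $T$, and let $G\in{}^pD^{\ge nK}(Y)$. If $R\ge1$ and $e\ge2n^4(K+2dR)$, then*
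$$\Delta(\mathrm{ev}^{-1}Y,\mathrm{ev}^*G)\in D^{\ge R}.$$

*Proof.* We use induction on $R$, for all the other data at once. By Corollary 3.2, (Δ3) lets us ignore $\mathrm{Bad}_{e,K}$ whenever $r\le R+1$.

*Step 1: strata with base points.* Take any $S$, any monic polynomial of degree $K$ over $S$, and any $s$ and $\mathcal G$ as in Lemma 4.2. We claim that the $!$-restriction of $\mathrm{ev}^*\mathcal G$ to $(s,0)$, and to each $Z_{m,i}$ with $m\ne0$, has $\Delta\in D^{\ge R+1}$.

We have $\dim Z_{m,i}\le N_e-\iota|m|$. So (4.1) and (Δ2) settle the point $(s,0)$ and all strata with $\iota|m|\ge R+1$. For $R=1$ there are no others.

For the remaining strata put
$$R'=R+1-\iota|m|,\qquad K'=\deg P'=K+(2d-3)|m|.$$
Then $1\le R'\le R-|m|$, and so $e-|m|\ge2n^4(K'+2dR')$. Multiplication by $E$ preserves leading coefficients. Apply the induction hypothesis on $Q_{e-|m|}$ to $G'[\iota|m|]$. It gives
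$$\Delta(Z_{m,i},\mathrm{ev}'^*G')\in D^{\ge R+1}.$$
By (4.1), $\mathrm{ev}'^*G'\in{}^pD^{\ge N_e}$. The claim now follows from Lemma 4.2(b) and (Δ3).

*Step 2: moving $T$ to the origin.* Take $S=\mathbb A^1$ and $\tilde P_\lambda(t)=\lambda^KP(t/\lambda)$. The monoid $\mathbb A^1$ acts on $\mathbb A^1\times Q_e$ by
$$z\cdot(\lambda,x)=\big(z\lambda,\ z^ex(t/z)\big).$$
The same formula defines an action on $J_{\tilde P}$, and $\mathrm{ev}$ is equivariant. The action preserves $\mathrm{lc}$, and it contracts $\mathbb A^1\times Q_e$ onto $\{0\}\times\hat X\,t^e$.

Let $\tilde\jmath:\mathbb G_m\times Y\to J_{\tilde P}$ be the immersion $(z,\xi)\mapsto z\cdot(1,\xi)$. Put
$$\mathcal G=R\tilde\jmath_*(\Lambda\boxtimes G)\in{}^pD^{\ge nK},\qquad\mathcal F=\mathrm{ev}^*\mathcal G.$$
Both are $\mathbb G_m$-equivariant.

Since $K\le e$, the map $\mathrm{ev}$ sends $\{0\}\times\hat Xt^e$ to one point. So $\mathcal F$ is constant there. By Lemma 4.1, $\hat X$ is acyclic, and the second and third terms of the triangle for $\Delta$ are both $R\Gamma(X^\circ)\otimes\mathcal G_{(0,0)}$. The map between them is the identity. Hence
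$$\Delta(\mathbb A^1\times Q_e,\mathcal F)=0.\tag{5.1}$$

The $!$-restriction of $\mathcal G$ to $\lambda=0$ vanishes. By Lemma 4.2(a), the $!$-restriction of $\mathcal F$ to $\{0\}\times Q_e^{\{0\}}$ therefore vanishes outside $\mathrm{Bad}_{e,K}$. By (Δ3) and Step 1, the $!$-restriction of $\mathcal F$ to $\{0\}\times Q_e$ has $\Delta\in D^{\ge R+1}$. With (5.1) this gives
$$\Delta(\mathbb G_m\times Q_e,\mathcal F)\in D^{\ge R}.$$

The action identifies this complex with $R\Gamma(\mathbb G_m)\otimes\Delta(Q_e,\mathrm{ev}^*Rj_*G)$, where $j:Y\to J_P$ is the inclusion. So $\Delta(Q_e,\mathrm{ev}^*Rj_*G)\in D^{\ge R}$.

*Step 3.* Step 1, with $S$ a point, now gives $\Delta(Q_e^T,\mathrm{ev}^*Rj_*G)\in D^{\ge R}$. By Lemma 4.2(a), on $Q_e^T\setminus\mathrm{Bad}_{e,K}$ this coefficient complex is the direct image of $\mathrm{ev}^*G$ from $\mathrm{ev}^{-1}Y$. We conclude by (Δ3) and (Δ1). ∎

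Call a map of complexes *$R$-connected* if its fibre lies in $D^{\ge R}$.

**Corollary 5.2.** *Let $T\subset\mathbb P^1$ be finite, $R\ge1$ and $e\ge2n^4(|T|+2dR)$. Then evaluation induces an $R$-connected map*
$$R\Gamma\big((X^\circ)^T\big)\to R\Gamma(Q_e^T).$$

*Proof.* For $|T|\le1$ it is an isomorphism by Lemma 4.1. Otherwise choose the coordinate so that $T=T'\sqcup\{\infty\}$. Apply Proposition 5.1 with $P=\prod_{v\in T'}(t-v)$, $Y=(X^\circ)^{T'}$ and $G=\Lambda$. It shows that $R\Gamma(X^\circ)\otimes R\Gamma(Q_e^{T'})\to R\Gamma(Q_e^T)$ is $R$-connected. Now induct on $|T|$. ∎

## 6. Banerjee's resolution

Let $\mathrm{Conf}_r$ be the space of ordered $r$-tuples of distinct points of $\mathbb P^1$. A superscript $\mathrm{sgn}$ denotes the sign-isotypic part for the symmetric group $S_r$.

Let $\mathcal C\subset\mathcal O(e)^{n+1}$ be the bundle of cones $\{F=0\}$ over $\mathbb P^1$. Let $\mathcal H$ be the $!$-restriction of $\Lambda$ to its zero section. The cohomology sheaves of $\mathcal H$ are geometrically constant, with stalks
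$$H^j_{\{0\}}(\hat X)=\tilde H^{j-1}(X^\circ).$$
By the Gysin sequence of $X^\circ\to X$, the only possibly nonzero stalks are
$$H^{n-1}_{\rm prim}(X)\ \ (j=n),\qquad H^{n-1}_{\rm prim}(X)(-1)\ \ (j=n+1),\qquad\Lambda(-n)\ \ (j=2n).\tag{6.1}$$
Put
$$L_r=R\Gamma(\mathrm{Conf}_r,\mathcal H^{\boxtimes r})^{\rm sgn}[3r](r).$$
By (6.1), $L_r\in D^{\ge(n-3)r}\subset D^{\ge2r}$.

**Theorem 6.1.** *Let $R\ge1$ and $e\ge24n^5R$. There is a spectral sequence converging to $H^*(M_e)$ whose first page in each total degree $i\le R$ is $\bigoplus_{r\ge0}H^i(L_r)$. If $X$ is defined over $\mathbb F_q$, it is Frobenius-equivariant.*

A first page of similar shape was found by Browning and Sawin [BS1] for affine hypersurfaces in exponentially many variables.

*Proof.* Put $Q'=Q_e\setminus0$. Consider the schemes of tuples $(x,v_1,\dots,v_r)\in Q'\times(\mathbb P^1)^r$ such that $x$ vanishes on the divisor $\sum v_j$. They are finite over $Q'$ and form a symmetric semisimplicial scheme.

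Let $C^r$ be the sign part of the direct image of $\Lambda$ from the $r$-th of these. Tuples with a repeated point do not contribute to it. So $C^r=(\pi_{r!}\Lambda)^{\rm sgn}$, where $\pi_r$ is the projection to $Q'$ from
$$V_r=\{(x,v)\in Q'\times\mathrm{Conf}_r:x(v_1)=\dots=x(v_r)=0\}.$$
As in [Ba, Lemma 2.11], the alternating sums of the face maps give an exact sequence
$$0\to j_!\Lambda_{M_e}\to C^0\to C^1\to\dots\to C^e\to0.$$
Indeed, at a point whose set $\Sigma$ of base points is nonempty, $C^\bullet$ is, up to nonzero scalars, the Koszul complex $\bigwedge^\bullet\Lambda^\Sigma$ of the vector $(1,\dots,1)$.

Apply $R\mathrm{Hom}(-,\Lambda)$. This filters $R\Gamma(M_e)$ with graded pieces
$$L_r'=R\Gamma(V_r,\pi_r^!\Lambda)^{\rm sgn}[r]=R\Gamma_{V_r}(Q'\times\mathrm{Conf}_r)^{\rm sgn}[3r](r).$$
The map $\pi_r$ is quasi-finite, and $\dim V_r\le N_e-(\iota-1)r$. So (P1) and (P2) give $L_r'\in D^{\ge(\iota-2)r}\subset D^{\ge r}$. For $r>R$, neither $L_r$ nor $L_r'$ has cohomology in degrees at most $R$.

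Let $r\le R$, and let $\mathcal C_r$ be the restriction of the $r$-fold product of $\mathcal C$ to $\mathrm{Conf}_r$. Pullback along the evaluation map $Q'\times\mathrm{Conf}_r\to\mathcal C_r$ defines $L_r\to L_r'$. We show that it is $(R+2)$-connected, which proves the theorem. Put $R_1=4R+2$, so that $e\ge2n^4(r+2dR_1)$.

For $I\subset\{1,\dots,r\}$, let $U_I\subset Q_e\times\mathrm{Conf}_r$ and $\mathcal C_{r,I}\subset\mathcal C_r$ be the open sets where the values at $v_j$ are nonzero for all $j\in I$. Let $\mathcal K$ be the fibre of the pullback map between their direct images of $\Lambda$ on $\mathrm{Conf}_r$.

Locally over $\mathrm{Conf}_r$, both spaces are open subsets of products. So the $!$-stalk of $\mathcal K$ at a closed point is the fibre of the map on the cohomology of the two fibres, shifted by $[-2r]$. Since $\hat X$ is acyclic, Corollary 5.2 puts this stalk in $D^{\ge R_1+2r}$.

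The Verdier dual of $\mathcal K$ thus lies in degrees at most $-R_1-2r$. Its compactly supported cohomology lies in degrees at most $-R_1$. Hence $R\Gamma(\mathcal C_{r,I})\to R\Gamma(U_I)$ is $R_1$-connected for every $I$.

By Mayer–Vietoris, the map on cohomology with supports in the loci where all $r$ values vanish is also $R_1$-connected. Replacing $Q_e$ by $Q'$ is harmless, because $R\Gamma_{\{0\}}(Q_e)\in D^{\ge N_e}$ and $N_e>R_1$. Taking sign parts and shifting by $3r\le3R$ finishes the proof. ∎

## 7. Proof of Theorem 1(b)

Let $X$ be admissible over $\mathbb F_q$, let $e\ge24n^5$, and put $R=\lfloor e/(24n^5)\rfloor$. Fix an isomorphism $\Lambda\cong\mathbb C$. For a cohomology group $H$, let $\mathrm{tr}^\vee H$ be the trace of geometric Frobenius on the dual of $H$. Let $\beta$ be the total dimension of the groups in (6.1). It is bounded in terms of $n$.

**The main term.** Poincaré duality gives
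$$L_r^\vee=R\Gamma_c\big(\mathrm{Conf}_r,(\mathcal H^\vee)^{\boxtimes r}\big)^{\rm sgn}[-r].$$
By (6.1), $\mathcal H^\vee$ has weight at most $1-j$ in degree $-j$. By Deligne's theorem [De2], the eigenvalues on $H^i(L_r)^\vee$ have absolute value at most $q^{-i/2}$.

We also have $\dim H^*(L_r)\le(2\beta)^r$. Indeed, the $S_r$-representation $H_c^*(\mathrm{Conf}_r)$ is independent of the characteristic, by the Fulton–MacPherson compactification. Over $\mathbb C$, the unordered configuration space has a Fox–Neuwirth decomposition into at most $2^r$ open cells, and the coefficients have total rank $\beta^r$.

Since $L_r\in D^{\ge2r}$, for $q\ge4\beta$ we get
$$\sum_r\sum_{i\ge R}q^{-i/2}\dim H^i(L_r)\le\sum_r(2\beta)^rq^{-\max(R/2,\,r)}\le4(2\beta/q)^{R/2}.\tag{7.1}$$

By Poincaré duality on $X^\circ$, the trace of Frobenius on $\mathcal H^\vee$ at a closed point $v$ is
$$1-q_v^{-n}\#X^\circ(\mathbb F_{q_v})=1-\sigma_v.$$
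It has absolute value at most $\beta q_v^{-2}$. So the product $\tau(X)$ converges absolutely and is positive.

Apply the trace formula on $\mathrm{Conf}_r/S_r$. Its rational points are the squarefree divisors $D$ of degree $r$. The shift $[-r]$ and the sign character together contribute a factor $-1$ for each closed point of $D$. Hence
$$\sum_{r,i}(-1)^i\,\mathrm{tr}^\vee H^i(L_r)=\sum_{D\text{ squarefree}}\ \prod_{v\mid D}(\sigma_v-1)=\tau(X).\tag{7.2}$$

In Theorem 6.1, compare the alternating traces in total degrees at most $R$ on the first page and on the abutment. They differ only by traces on subquotients of the first page in degree $R$. So (7.1) and (7.2) give
$$\sum_{i\le R}(-1)^i\,\mathrm{tr}^\vee H^i(M_e)=\tau(X)+O\big((2\beta/q)^{R/2}\big).\tag{7.3}$$

**Duality on $M_e$.** The open set $M^\circ=M_e\setminus\mathrm{Bad}_{e,1}$ is smooth of dimension $N_e$, since $H^1(f_x^*\mathcal T)=0$ on it. Its complement has dimension at most $N_e-R-2$.

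For $i\le R$, (P1) and (P2) give $H^i(M_e)\cong H^i(M^\circ)$. The dimension bound gives $H_c^{2N_e-i}(M^\circ)\cong H_c^{2N_e-i}(M_e)$. Therefore
$$H_c^{2N_e-i}(M_e)(N_e)\cong H^i(M_e)^\vee\qquad(i\le R).\tag{7.4}$$

**The remaining degrees.** Consider the affine scheme of triples $(x,y,y')$ with $x\in Q_e$ and $y,y'\in H^0(\mathcal O(e-1))^{n+1}$, satisfying
$$x\cdot y=1,\qquad x\cdot y'=t^{2e-1}.$$
These equations force $x\in M_e$. Conversely, for $x\in M_e$ the map $y\mapsto x\cdot y$ is onto $H^0(\mathcal O(2e-1))$, because two general linear combinations of the $x_j$ have no common zero. So this scheme is an affine-space bundle over $M_e$.

Katz [Ka, Theorem 12] bounds the total compactly supported Betti number of a subscheme of $\mathbb A^N$ defined by $r$ equations of degree at most $d$ by $3(d+2)^{N+r}$. Here $N+r=O(ne)$. So $\dim H_c^*(M_e)\le C^e$, with $C$ depending only on $n$.

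For $i>R$, Deligne's theorem bounds the eigenvalues on $H_c^{2N_e-i}(M_e)(N_e)$ by $q^{-R/2}$. Combine this with the trace formula, (7.3) and (7.4). After enlarging $C$,
$$\big|q^{-N_e}\#M_e(\mathbb F_q)-\tau(X)\big|\le C^eq^{-R/2}\le C^eq^{-e/(96n^5)}.$$
For $q\ge q_0(n)$, the right side is at most $q^{-e/(100n^5)}$. Finally, $\#M_e(\mathbb F_q)=(q-1)\,\#\mathrm{Mor}_e(\mathbb P^1,X)(\mathbb F_q)$. ∎
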